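\documentclass[preprint,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}
\title{Can the $\nu=\frac{1}{2}$ state stay gapped at $N_\phi=2(N-1)$?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A gap found in a small system has thermodynamic meaning only if it survives as the system grows. At $\nu=1/2$ this has been a point of dispute. Rezayi and Read (RR) \cite{RR} took $N$ electrons on a sphere with flux $N_\phi=2(N-1)$ to represent the compressible state of Halperin, Lee and Read \cite{HLR}. Jain \cite{Jain} objected that some of these systems, such as $(N,N_\phi)=(9,16)$, have the non-degenerate ground state and the gap of an incompressible liquid. Later numerical and composite fermion studies indicate that the gap shrinks with $N$ \cite{Scaling}, but an extrapolation cannot exclude a small limiting value. We prove below, for every short-range two-body interaction, that {\em the gap at $N_\phi=2(N-1)$ tends to zero unless particle-hole symmetry is spontaneously broken}. We also prove, with no such proviso, that the gaps at $\nu=n/(2n\pm1)$ tend to zero as $n\to\infty$. No trial wave function or effective theory is used. The Coulomb interaction is covered for any fixed screening length, but not without screening.

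We consider spin-polarized electrons in the lowest Landau level, with unit magnetic length. Put $Q=N_\phi/2$. The sphere has radius $R=\sqrt Q$ and carries $d=2Q+1$ orbitals. Let $|x\rangle$ be the normalized coherent state at $x$, let $|x-y|$ be the geodesic distance, and let $\mu$ be the uniform measure of total mass $d$. Then
\[
\int d\mu(x)\,|x\rangle\langle x|=1,\qquad |\langle x|y\rangle|\le e^{-|x-y|^2/4}.
\]
The operator $c(\varphi)$ annihilates the orbital $\varphi$, and $\hat n(x)=c^\dagger(x)c(x)$. The Hamiltonian $H$ is two-body and rotation invariant. It is short ranged in the sense that
\begin{equation}
[c(x),H]=\int K_x(dy)\,c^\dagger(y_1)c(y_2)c(y_3),\qquad
\int |K_x|(dy)\sum_{i=1}^3e^{\kappa|x-y_i|}\le g,
\label{short}
\end{equation}
with $0<\kappa\le\frac12$ and $g$ independent of $Q$. This includes $e^{-r/\lambda}/r$ and any finite set of Haldane pseudopotentials \cite{F1}. Throughout, $C$ and $c$ are positive constants that depend only on $\kappa$.

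We say that $(N,N_\phi)$ {\em has gap $\Delta>0$} if its two lowest levels, counted with multiplicity, differ by at least $\Delta$. Its ground state is then non-degenerate and uniform, as in the systems singled out in Ref.~\cite{Jain}. Our main result is the following.

{\em Suppose that $(N,N_\phi)$ and $(N',N_\phi)$, with $N\ne N'$, both have gap $\Delta$. Let $\rho_M$ and $\rho'_M$ be the reduced density matrices of their ground states on the $M$ orbitals nearest to a pole. Then}
\begin{equation}
\tfrac12\|\rho_M-\rho'_M\|_1\ge0.9\quad\mbox{\em for }M\ge\min(d,M_0),\qquad
M_0=C(\xi\ln\xi)^6,\quad \xi=2+g/\Delta .
\label{main}
\end{equation}
The point is that $M_0$ is independent of the size of the sphere, although the two densities may differ by only $1/d$.

Let us apply this to the RR sequence. The antiunitary conjugation $c\leftrightarrow c^\dagger$ changes $H$ by a constant and a rotation invariant one-body term \cite{Girvin}, which is a multiple of the particle number by Schur's lemma. At $N_\phi=2(N-1)$ we have $d=2N-1$. The conjugate of a ground state with gap $\Delta$ is therefore the ground state of $N-1$ electrons {\em on the same sphere}, with the same gap. Let $\delta_M$ be the trace distance between $\rho_M$ and its conjugate $\rho_M'$. By (\ref{main}), for $C\le M\le d$,
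\begin{equation}
\delta_M<0.9\quad\Longrightarrow\quad \Delta\le Cg\,M^{-1/6}\ln M .
\label{bound}
\end{equation}
Suppose the symmetry is unbroken along some sequence of sizes, meaning that $\delta_M\to0$ for each fixed $M$. Then the gap along that sequence tends to zero. If instead the gap stays above $\Delta$, the observable ${\rm sgn}(\rho_{M_0}-\rho'_{M_0})$ is an order parameter. It is odd under conjugation, has norm one, involves a fixed number of orbitals, and has expectation value at least $0.9$ at all large sizes. The same argument applies at $N_\phi=2N-{\cal S}$ for every shift ${\cal S}\neq1$.

That a symmetric gapped state must have ${\cal S}=1$ is expected from the relation between the shift and the Hall viscosity \cite{Visc}, which presupposes a topological phase. To our knowledge it has not been derived from the gap alone. Rigorous results on Landau level gaps include the recent lower bound at $\nu=1/3$ \cite{Laughlin}, while the exact solution of Ref.~\cite{Karlhede} at $\nu=1/2$ concerns a restricted Hilbert space. Standard locality estimates separate the two states in (\ref{main}) only on a region of diameter $\xi\ln N$, which gives no order parameter. Known ways of passing from local to global agreement assume an entropy law or a Markov property \cite{Kim,SKK}.

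We borrow Lieb-Robinson bounds and Gaussian filtering \cite{LR,HK}, dressed charges \cite{BBDF}, localized frames \cite{BD}, the idea of cleaning an operator off a region \cite{BT}, and Kim's use of strong subadditivity for a mixture of ground states \cite{Kim}. The new step is to slide regions rigidly through the liquid. This lets us cut a slit across the smallest rectangle that distinguishes the two states, leaving two narrow necks. If that rectangle were large, the necks would have to carry more information than they can hold.

We now prove (\ref{main}), beginning with locality. Denote the two ground states by $\psi$ and $\psi'$. For an even operator $A$ put
\[
\omega_A(\varphi)=\|[A,c(\varphi)]\|+\|[A,c^\dagger(\varphi)]\|,\qquad\mbox{so that}\qquad
\omega_A(\varphi)\le\int d\mu(x)|\langle x|\varphi\rangle|\,\omega_A(x).
\]
Let $A(t)=e^{iHt}Ae^{-iHt}$. Moving the time evolution onto $c(x)$ and using (\ref{short}), we see that $\omega_{A(t)}(x)$ changes at a rate of at most $\int|K_x|\sum_i\omega_{A(t)}(y_i)$. Gronwall's inequality then gives, for any region $\Omega$,
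\begin{equation}
\omega_{A(t)}(x)\le e^{g|t|-\kappa\,{\rm dist}(x,\Omega)}\sup_y e^{\kappa\,{\rm dist}(y,\Omega)}\omega_A(y).
\label{LR}
\end{equation}
Call $A$ {\em attached} to $\Omega$ if it is Hermitian, conserves particle number, has $\|A\|\le1$, and the supremum in (\ref{LR}) is at most $C$. For example, $\hat n(y)$ is attached to the point $y$. Given a length $a$, let $\bar A$ be the average of $A(t)$ over a centered Gaussian distribution of variance $a/(g\Delta)$. For attached $A$,
\begin{equation}
\|(\bar A-\langle A\rangle_\psi)\psi\|\le e^{-ca/\xi},\qquad
\omega_{\bar A}(x)\le Ce^{-cr/\xi}\quad\mbox{if }r={\rm dist}(x,\Omega)\ge a,
\label{filter}
\end{equation}
and likewise for $\psi'$. The first bound holds because the average multiplies a transition of energy $E\ge\Delta$ by $e^{-aE^2/2g\Delta}$. The second follows from (\ref{LR}) for $|t|\le\kappa r/2g$ and from the Gaussian tail for larger $|t|$.

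To speak of entropies we need independent local modes. Divide the sphere into cells of diameter at most $\sigma$ and measure $\mu_j\ge c\sigma^2$, choose a site $x_j$ in each, and put $F=\sum_j\mu_j|x_j\rangle\langle x_j|$. The $y$-derivative of $|y\rangle\langle y|$ has matrix elements between coherent states with Gaussian decay. Hence
\[
\sup_x\int d\mu(y)\,e^{|x-y|}|\langle x|1-F|y\rangle|\le C\sigma .
\]
This norm is submultiplicative, so for a small fixed $\sigma$ the binomial series for $F^{-1/2}$ converges in it. The orbitals $\varphi_j=\sqrt{\mu_j}F^{-1/2}|x_j\rangle$ therefore satisfy
\[
\sum_j|\varphi_j\rangle\langle\varphi_j|=1,\qquad|\langle x|\varphi_j\rangle|\le Ce^{-|x-x_j|}.
\]
For any family of orbitals whose Gram matrix obeys $\Gamma\le1$, the operators
\begin{equation}
a_j=c(\varphi_j)+\sum_k\big(\sqrt{1-\Gamma}\,\big)_{jk}\,e_k
\label{modes}
\end{equation}
are canonical fermions. Here the $e_k$ are auxiliary fermions kept in their vacuum. The state of the $a_j$ is determined by its normal-ordered moments, which equal those of the $c(\varphi_j)$. For our full family $\Gamma$ is a projection, and $c(x)=\sum_j\langle x|\varphi_j\rangle a_j$. Let $\rho_\Omega$ and $\rho'_\Omega$ be the states that $\psi$ and $\psi'$ induce on the sites in $\Omega$, and put $D(\Omega)=\frac12\|\rho_\Omega-\rho'_\Omega\|_1$.

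We shall pass between $D$ and operators in both directions. First, {\em there is an $A$ attached to $\Omega$ with $\langle A\rangle_\psi-\langle A\rangle_{\psi'}=2D(\Omega)$}. To obtain it, take the optimal observable on the sites of $\Omega$, which can be chosen to conserve particle number, and evaluate it in the auxiliary vacuum. The expansion of $c(x)$ in the $a_j$ bounds $\omega_A$. Both states are singlets, so $A$ may be rotated to any position without changing its expectation values.

Second, suppose that $A$ is even and Hermitian, and that $\|(A-\alpha)\psi\|$, $\|(A-\alpha')\psi'\|$ and $\sum_{x_j\notin\Omega}\omega_A(\varphi_j)$ are all at most $\epsilon$. Then
\begin{equation}
D(\Omega)\ge1-C\epsilon^2/(\alpha-\alpha')^2 .
\label{sharp}
\end{equation}
Indeed, averaging $A$ over conjugation by the Majorana operators outside $\Omega$ changes it by at most $C\epsilon$ and yields an observable in $\Omega$. By Chebyshev's inequality, comparing its measured value with $(\alpha+\alpha')/2$ identifies the state with the stated accuracy. The same proof works with an orthonormal basis of orbitals in place of the $\varphi_j$.

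The information that $\Omega$ holds about which state is present is
\[
\chi(\Omega)=S\big(\tfrac12\rho_\Omega+\tfrac12\rho'_\Omega\big)-\tfrac12S(\rho_\Omega)-\tfrac12S(\rho'_\Omega),
\]
where $S$ is the von Neumann entropy. There is an absolute constant $0<\eta<\frac12$ such that
\begin{equation}
D\le\eta\ \Rightarrow\ \chi\le0.1,\qquad D\ge1-\eta\ \Rightarrow\ \chi\ge0.6 .
\label{holevo}
\end{equation}
The first implication is the Alicki-Fannes continuity of the conditional entropy of one classical bit, which is uniform in the dimension of $\Omega$ \cite{AF}. The second follows from the Holevo and Fano inequalities, since $\ln2>0.6$.

We next identify the smallest rectangle that distinguishes the states. If $R\le C(\xi\ln\xi)^3$, then $d\le M_0$ and (\ref{main}) just says that $\psi\perp\psi'$. We may thus assume that $R$ is larger. Let $u$ and $z$ be $R$ times the longitude and latitude. A rectangle of length $P$ and height $h$ is any rotated copy of $\{0\le u\le P,\ |z|\le h/2\}$, and its {\em size} is $P+h$. We only need sizes below $\sqrt R$, where distances are Euclidean up to an additive error less than one.

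Let $\ell$ be the infimum of the sizes of rectangles with $D\ge\eta$. The expectation values of $\hat n(y)$ in the two states differ by at least $1/d$. Equations (\ref{filter}) and (\ref{sharp}) with $a=C\xi\ln d$ therefore give $\ell\le C\xi\ln d$. Our aim is to improve this to
\begin{equation}
\ell\le\ell_0=C(\xi\ln\xi)^3 .
\label{aim}
\end{equation}
Suppose that (\ref{aim}) fails. Turning the axes if necessary, we can choose a rectangle with $D\ge\eta$, $P\ge h$ and $\ell\le P+h\le\ell+3$. Put
\[
b=C_0\,\xi\ln\ell .
\]
We call a quantity {\em negligible} if it is at most $C\ell^Ce^{-cb/\xi}$. We choose $C_0$ so large that all such quantities below are smaller than $\ell^{-10}$. We then choose the constant in $\ell_0$ so large that $b\le\ell/1000$.

The sliding operation is constructed as follows. Let $T$ be a coordinate rectangle of size at most $C\ell$ centered on the equator, and let $T^+$ be its $b$-neighborhood. Let $|s|\le\ell^4$, and let ${\cal R}_s$ be the rotation that translates $u$ by $s$. There is a number-conserving unitary $W$ with three properties:

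(a) $W$ fixes both $\psi$ and $\psi'$, up to phases and negligible errors;

(b) $\|Wc(x)W^\dagger-c({\cal R}_s|x\rangle)\|$ is negligible for $x\in T$;

(c) $\|[W,c(x)]\|\le\ell^Ce^{-cr/\xi}$ if $x$ is at distance $r\ge b$ from the region swept out by $T^+$.

To see this, write the generator of ${\cal R}_s$ as
\[
J=L_z/R=\int d\mu\,f\,\hat n,\qquad f=\frac{Q+1}{R}\sin\frac zR,\qquad |f|\le2|z| .
\]
Since $J$ commutes with $H$, we may replace $\hat n$ here by its filtered version $\bar n$, with $a=b$. Define
\[
G=\int_{T^+}d\mu\,f\,\bar n,\qquad W=e^{-isJ}e^{is(J-G)} .
\]
The operator $J-G$ is the integral of $f\bar n$ outside $T^+$. By (\ref{filter}), its commutator with $c(x)$ is negligible for $x\in T$, which gives (b). Moreover $dW/ds=-iG_sW$, where $G_s=e^{-isJ}Ge^{isJ}$ is the integral of $f\bar n$ over ${\cal R}_sT^+$. By (\ref{filter}), each of $\psi$ and $\psi'$ is an eigenvector of $G_s$ up to a negligible error, and $\|[G_s,c(x)]\|\le\ell^Ce^{-cr/\xi}$. Integration over $s$ gives (a) and (c).

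We use $W$ first to cut the slit. For $20b\le p,q\le 2\ell$ define three disjoint sets,
\begin{align*}
X(p)&=\{-p\le u<-4b,\ |z|\le h/2+10b\},\\
Y(q)&=\{4b<u\le q,\ |z|\le h/2+10b\},\\
Z&=\{|u|\le4b,\ h/2\le|z|\le h/2+10b\}.
\end{align*}
Their union $U(p,q)$ is a rectangle with the slit $\{|u|\le4b,\ |z|<h/2\}$ removed. The two necks $Z$ contain at most $Cb^2$ sites. We claim that
\begin{equation}
\chi(U(p,q))\le0.1\ \ \mbox{if }p+q\le P-30b,\qquad
\chi(U(p,q))\ge0.6\ \ \mbox{if }p+q\ge P+40b .
\label{jump}
\end{equation}
In the first case $U$ lies in a rectangle of size at most $P+h-10b<\ell$. Hence $D<\eta$, and (\ref{holevo}) applies.

In the second case, take an operator $A$ attached to our chosen rectangle, with expectation values differing by at least $2\eta$. Rotate it so that this rectangle becomes $\{-p+20b\le u\le -p+20b+P,\ |z|\le h/2\}$, and filter it with $a=b$. The rod
\[
T=\{-p+8b\le u\le-p+18b,\ |z|\le h/2+b\}
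\]
lies a distance $2b$ to the left of the rectangle, so $\omega_{\bar A}$ is negligible on $T$. Slide the rod by $s=p-13b$ and put $A'=W\bar AW^\dagger$.

By (a) and (\ref{filter}), $\psi$ and $\psi'$ are eigenvectors of $A'$ up to negligible errors, with eigenvalues at least $2\eta$ apart. By (b), $\omega_{A'}$ is negligible on the displaced rod, which covers the slit with a margin $b$. The swept region and the rectangle of $A$ both lie at least $7b$ inside the outer boundary of $U$. By (c) and (\ref{filter}), $\omega_{A'}$ therefore decays as $\ell^Ce^{-cr/\xi}$ away from these two regions. It follows that $\sum_{x_j\notin U}\omega_{A'}(\varphi_j)$ is negligible. Equations (\ref{sharp}) and (\ref{holevo}) now give the second half of (\ref{jump}).

We use $W$ a second time to show that the two sides of the slit are almost independent. For $X=X(p)$ and $Y=Y(q)$, we claim that
\begin{equation}
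\|\rho_{XY}-\rho_X\otimes\rho_Y\|_1\ \mbox{is negligible},
\label{product}
\end{equation}
and likewise for $\psi'$. The two sets contain $k\le C\ell^2$ sites in all. Decay of correlations controls the trace norm only at separations of order $\xi k$ \cite{BH}, so we first move $X$ that far. Take for $T$ the rectangle $X$ enlarged by $b$ on each side, and slide it to the left by $\Lambda=C_1\xi\ell^2$. There is room to do so, because $\ell\le C\xi\ln d$ and our lower bound on $R$ give $\Lambda\le R/10$.

Put $\tilde\varphi_j={\cal R}_{-\Lambda}\varphi_j$ for sites in $X$, and $\tilde\varphi_j=\varphi_j$ for sites in $Y$. By (b) and (c), $Wc(\varphi_j)W^\dagger-c(\tilde\varphi_j)$ is negligible for all these sites. The Gram matrices of the two families differ only in the entries between $X$ and $Y$. These entries are negligible in $\Gamma$ and at most $Ce^{-c\Lambda}$ in $\tilde\Gamma$. Shrinking the $\tilde\varphi_j$ by a factor $1-Cke^{-c\Lambda}$ ensures that $\tilde\Gamma\le1$. Define $a_j$ and $\tilde a_j$ by (\ref{modes}) for the two $k$-member families, with the same auxiliary fermions. Since
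\[
\|\sqrt{1-\Gamma}-\sqrt{1-\tilde\Gamma}\|\le\|\Gamma-\tilde\Gamma\|^{1/2},
\]
the difference $Wa_jW^\dagger-\tilde a_j$ is negligible.

Two sets of $k$ canonical modes that agree to within $\epsilon$, mode by mode, define states that agree to within $Ck\epsilon$ in trace norm \cite{F2}. Together with (a), this shows that $\rho_{XY}$ differs negligibly from the state $\tilde\rho$ of the $\tilde a_j$.

It remains to factorize $\tilde\rho$. Let $A_1$ and $A_2$ be normal-ordered monomials in the $c(\tilde\varphi_j)$ and $c^\dagger(\tilde\varphi_j)$ belonging to $X$ and to $Y$ respectively. Their sites are at least $\Lambda/2$ apart. We show that
\begin{equation}
|\langle A_1A_2\rangle-\langle A_1\rangle\langle A_2\rangle|\le\ell^Ce^{-c\Lambda/\xi}.
\label{cluster}
\end{equation}
Suppose first that both conserve particle number. The spectral decomposition gives, as in Ref.~\cite{HK},
\[
\langle A_1A_2\rangle-\langle A_1\rangle\langle A_2\rangle=\tfrac12\langle[A_1,A_2]\rangle
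+\frac{i}{2\pi}\,{\rm P}\!\!\int\frac{dt}{t}\,e^{-t^2/2\tau^2}\langle[A_1(t),A_2]\rangle+O(e^{-\tau^2\Delta^2/2}).
\]
Take $\tau^2=\Lambda/(g\Delta)$. For $|t|<e^{-\Lambda}/g$ use $\|[H,A_1]\|\le Cgk$. From there up to $|t|=\kappa\Lambda/4g$ use (\ref{LR}), which bounds the commutator by $Ck^2e^{g|t|-\kappa\Lambda/2}$. Beyond that use the Gaussian factor. This gives (\ref{cluster}).

Charged monomials need a separate argument, because the gap is assumed only at fixed $N$. The left side of (\ref{cluster}) vanishes unless $A_1$ and $A_2$ change the particle number by opposite amounts $\pm w$. For $w\ne0$, let $\bar N$ be the integral of $\bar n$, with $a=\Lambda/8$, over the $\Lambda/4$-neighborhood of the displaced $X$. The integral of $\bar n$ over the whole sphere is the particle number. Hence (\ref{filter}) gives $[\bar N,A_1A_2]=wA_1A_2$ up to an error $\ell^Ce^{-c\Lambda/\xi}$. It also shows that $\psi$ is an eigenvector of $\bar N$ to the same accuracy. Taking the expectation value of the commutator gives (\ref{cluster}).

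The moments within $X$ are unchanged by the rotation. Reordering a normal-ordered monomial into the form $A_1A_2$, and undoing the shrinking, cost at most $\ell^Ce^{-c\Lambda}$. Each matrix element of a $k$-mode density matrix is a signed sum of at most $2^k$ normal-ordered moments. Thus
\[
\|\tilde\rho-\rho_X\otimes\rho_Y\|_1\le8^k\ell^Ce^{-c\Lambda/\xi},
\]
which is negligible for a large fixed $C_1$. This proves (\ref{product}).

We can now count the information that passes through the necks. All our states are even, so strong subadditivity holds for them \cite{AM}. By (\ref{product}) and Fannes' inequality, the mutual information satisfies $I(X{:}Y)\le1$. Adding a site changes an entropy by at most $\ln2$. Hence, in either state,
\begin{equation}
I(X{:}Y|Z)\le I(X{:}Y)+2|Z|\ln2\le Cb^2 ,
\label{upper}
\end{equation}
where $|Z|$ is the number of sites in the necks.

For a lower bound, put $m=\lfloor P/70b\rfloor-1$. For $0\le i,j\le m$ define
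\[
p_i=20b+70bi,\qquad q_j=P-50b-70b(m-j),\qquad U_{ij}=U(p_i,q_j).
\]
Then $q_0\ge20b$ and $p_i+q_j=P-30b+70b(i+j-m)$. Each of the quantities
\[
I_{ij}=S(U_{i-1,j})+S(U_{i,j-1})-S(U_{i-1,j-1})-S(U_{ij}),\qquad1\le i,j\le m,
\]
is a conditional mutual information, and so is non-negative in any even state. Apply this to the equal mixture of $\psi$ and $\psi'$. We find
\[
\tfrac12(I_{ij}+I'_{ij})\ge\chi(U_{ij})+\chi(U_{i-1,j-1})-\chi(U_{i-1,j})-\chi(U_{i,j-1}),
\]
where $I_{ij}$ and $I'_{ij}$ refer to $\psi$ and $\psi'$. By (\ref{jump}), the right side is at least $0.4$ for each of the $m$ pairs with $i+j=m+1$. On the other hand, the sum of all the $I_{ij}$ telescopes:
\[
\sum_{i,j}I_{ij}=S(U_{0m})+S(U_{m0})-S(U_{00})-S(U_{mm})\le I\big(X(p_m){:}Y(q_m)\,|\,Z\big),
\]
where the inequality is the chain rule. With (\ref{upper}) we obtain $0.4\,m\le Cb^2$. Since $P\ge\ell/2$, this says that $\ell\le Cb^3=C(C_0\xi\ln\ell)^3$. That is impossible for $\ell>\ell_0$ when the constant in $\ell_0$ is large enough. This proves (\ref{aim}).

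Finally we return to orbitals. By (\ref{aim}) there is an operator attached to a cap of radius $2\ell_0$ about the pole, whose expectation values differ by at least $2\eta$. Filter it with $a=\ell_0$. Number the orbitals $|k\rangle$ from the pole, starting at $k=0$. At distance $r$ from the pole, the weights $|\langle k|x\rangle|^2$ form a binomial distribution of mean at most $r^2/2$. The Cauchy-Schwarz inequality, with weights $e^k$ and $(1+k)^2$ respectively, gives
\[
\sum_{k\ge M}|\langle k|x\rangle|\le Ce^{(r^2-M)/2},\qquad\sum_k|\langle k|x\rangle|\le C(1+r^2).
\]
Use the first bound for $r\le4\ell_0$, and the second together with (\ref{filter}) for larger $r$. For $M\ge20\ell_0^2$ this yields $\sum_{k\ge M}\omega_{\bar A}(|k\rangle)\le C\ell_0^Ce^{-c\ell_0/\xi}$. Equation (\ref{sharp}) now gives (\ref{main}), and the proof is complete.

The same result governs the approach to $1/2$ through the fractions $n/(2n\pm1)$. These are represented by the systems with $N_\phi=2(N-1)\pm(N-n^2)/n$ \cite{Jain}. Let $\Delta_n^\pm$ be the lower limit of their gaps as $N\to\infty$ at fixed $n$. Solving for $N$ shows that a given large flux admits such a system exactly when $2n\pm1$ divides $2N_\phi+3$. Any finite collection of these fractions therefore occurs together on arbitrarily large spheres, with different values of $N$. By (\ref{main}), those with $\Delta_n^\pm>\Delta$ have density matrices on $M_0$ orbitals at mutual trace distance at least $0.9$. The set of such density matrices is compact, so the number of these fractions is bounded in terms of $\kappa$ and $g/\Delta$. Hence
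\[
\lim_{n\to\infty}\Delta_n^\pm=0
\]
for every interaction satisfying (\ref{short}). Sum rule arguments predict a definite rate of decay \cite{Sum}, but they rely on identifying the shift with the Hall viscosity.

These results do not prove that the $\nu=1/2$ state is compressible, and our constants are too large to be applied at $N=9$. Nor do they decide whether particle-hole symmetry is broken for a given interaction, although numerical work in the lowest Landau level indicates that it is not \cite{PH}. They do fix what a gap at $N_\phi=2(N-1)$ can mean. For a short-range interaction, a gap of the kind pointed out in Ref.~\cite{Jain} is either a finite size effect or a sign of broken particle-hole symmetry. Its disappearance, in turn, does not by itself establish compressibility, because (\ref{bound}) applies equally to a symmetric incompressible phase, such as the one proposed in Ref.~\cite{Son}.

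\begin{thebibliography}{99}
\bibitem{F1} For a projected potential, $[c(x),H]=\int d\mu(y)d\mu(y')\langle x|y\rangle V(|y-y'|)\,\hat n(y')c(y)$, so (\ref{short}) holds when $|V|e^{\kappa r}$ is integrable uniformly in $Q$. The pseudopotential of relative angular momentum $m$ is, by Schur's lemma, a bounded multiple of $\int d\mu(y)B^\dagger(y)B(y)$. Here $B(y)$ annihilates the highest-weight pair state at $y$. That state involves only the $m+1$ orbitals nearest to $y$, whose overlaps with $|x\rangle$ have Gaussian decay.
\bibitem{F2} Let $\pi$ and $\tilde\pi$ be the two representations of the $k$-mode algebra, and let $\Theta$ be the average of $\pi(\gamma)\tilde\pi(\gamma)^\dagger$ over all Majorana monomials $\gamma$. Then $\|\Theta-1\|\le Ck\epsilon$, and $\pi(O)\Theta=\Theta\tilde\pi(O)$ for every $O$. Hence $\|\pi(O)-\tilde\pi(O)\|\le Ck\epsilon\|O\|$.
\end{thebibliography}

\end{document}
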